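# The K-theoretic Farrell–Jones conjecture for amalgams, HNN extensions and one-relator groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K-theoretic Farrell–Jones conjecture, with coefficients in arbitrary additive categories, passes to amalgamated products and HNN extensions whose edge groups have finite cohomological dimension. It follows that the conjecture holds for all one-relator groups, and that it is closed under extensions among groups of finite cohomological dimension. For every such group, the conjecture is equivalent to its analogue for homotopy K-theory. The proof iterates the exact sequence of categories that underlies Tamme's proof of excision.

## 1. Introduction

Tamme [Ta] proved Suslin's excision theorem using an exact sequence of categories whose middle term is a lax pullback. Land and Tamme [LT1, LT2] then described the failure of excision for all pullbacks and pushouts of rings. For the pushouts arising from group theory, the error terms are Waldhausen's Nil groups [Wa]. They are the obstacle to proving that the Farrell–Jones conjecture passes to amalgams, HNN extensions and semidirect products with $\mathbb Z$. We show that they have the form the conjecture predicts.

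Call $G$ an **FJ group** if the assembly map
$$H_n^G(E_{\mathrm{VCyc}}G;\mathbf K_{\mathcal A})\longrightarrow K_n(\mathcal A\rtimes G)$$
of [BR] is bijective for all $n\in\mathbb Z$ and all additive categories $\mathcal A$ with $G$-action.

Let $\mathcal X$ be the smallest class of groups with the following properties:

- it contains the trivial group and is closed under directed unions;
- it contains $G$ whenever there is a finite-dimensional contractible $G$-CW complex with stabilisers in $\mathcal X$.

This class contains all groups of finite cohomological dimension and all torsion-free groups in Kropholler's class $\mathrm{LH}\mathfrak F$ [Kr]. Its members are torsion-free, by Smith theory.

**Theorem A.** *Let $G$ act on a tree without inversions. If the vertex stabilisers are FJ groups and the edge stabilisers lie in $\mathcal X$, then $G$ is an FJ group.*

**Corollary B.**

1. *Every one-relator group is an FJ group.*
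2. *Let $1\to N\to G\to Q\to 1$ be exact, where $N\in\mathcal X$ is an FJ group and $Q$ is a torsion-free FJ group. Then $G$ is an FJ group.*
3. *The FJ groups of finite cohomological dimension are closed under extensions, amalgamated products and HNN extensions.*

For example, (3) covers every group with a finite subnormal series whose factors are free, torsion-free hyperbolic, or torsion-free CAT(0).

The next theorem assumes no case of the conjecture for $G$.

**Theorem C.** *Let $G\in\mathcal X$ and let $\mathcal A$ be an additive category with $G$-action. Then the assembly map for Bass's Nil theory $NK$ is an equivalence. Consequently the assembly maps for $K$ and for homotopy K-theory $KH$ have the same cofibre.*

The proofs also give a result about rings that need not be coherent.

**Theorem D.** *Let $d\ge2$, let $A$ be a ring of weak global dimension at most $d$, and let $M$ be an $A$-bimodule that is flat on the left. Then $K_n(A)\to K_n(T_AM)$ is bijective for $n\ge d$. In particular, $NK_n(A)=0$ for $n\geq d$. For every $d\ge2$ there is such a ring with $NK_{d-1}(A)\ne0$.*

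### Previous results

FJ groups include hyperbolic groups [BLR] and CAT(0) groups [We]. They are closed under subgroups and directed colimits. An extension is an FJ group if the quotient and the preimages of its virtually cyclic subgroups are FJ groups. See [Lü] for these inheritance properties, which we use freely.

Theorem A and Corollary B were known in special geometric situations. These include acylindrical actions on trees [Kn], graphs of abelian groups [GMR], hyperbolic-by-cyclic groups [BFW], normally poly-free groups [BKWu], and certain mapping tori of relatively hyperbolic groups [AGH]. To my knowledge the general statements were open, including the case of torsion-free one-relator groups.

For $KH$, where no Nil terms occur, Bartels and Lück [BL] proved inheritance under actions on trees. Waldhausen [Wa] proved that his Nil groups vanish for regular coherent rings, and Vogel [V1] extended this work. In the preprint [V2], Vogel gives a vanishing theorem under a regularity condition without coherence, and a large class of groups with trivial Whitehead groups. Those results concern regular coefficients. For general coefficients the Nil terms are nonzero, already for $G=\mathbb Z$, so vanishing theorems cannot give Theorems A and C.

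### Method

Section 3 iterates a lax pullback sequence of the kind used in [Ta, LT1, LT2]. The iteration is modelled on Efimov's tower of deformed tensor algebras [Ef]. Section 4 deduces a vanishing range for the K-theory of coconnective algebras. For regular coherent base rings, results of this kind are due to Burklund–Levy [BuL] and Efimov. We need only finite weak dimension.

Section 5 uses this range to resolve coconnective algebras by tensor algebras, in a manner dual to Dundas's cubical argument [Du]. Section 6 uses the dimension of the group. Section 7 reduces arbitrary coefficients to coefficients of weak dimension two. The only geometric input is the conjecture for free groups, in the form proved in [BKW].

We do not treat edge groups with torsion, L-theory, or the version with finite wreath products.

## 2. The obstruction

Throughout, $K$ is nonconnective K-theory. A *$G$-category* is a small idempotent complete stable $\infty$-category with $G$-action. Exact sequences are understood up to idempotent completion.

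For a $G$-set $X$, let $\mathcal C\otimes X=\bigoplus_X\mathcal C$ with the diagonal action, and put
$$K_{\mathcal C}(X)=K((\mathcal C\otimes X)_{hG}).$$
For a functor $F$ from the orbit category of $G$ to spectra, put
$$O(F)=\operatorname{cofib}\Big(\operatorname*{colim}_{G/V,\ V\in\mathrm{VCyc}}F(G/V)\to F(G/G)\Big),$$
and write $O(\mathcal C)=O(K_{\mathcal C})$. Thus $G$ is an FJ group exactly when $O(\operatorname{Perf}\mathcal A)=0$ for all $\mathbb Z$-linear categories $\mathcal A$ with $G$-action.

We use the following formal facts.

- The functor $F\mapsto O(F)$ preserves colimits.
- The functor $\mathcal C\mapsto K_{\mathcal C}$ preserves filtered colimits and sends exact sequences to cofibre sequences.
- $O(\mathcal C\otimes G/H)$ is the obstruction for the group $H$ with coefficients in $\mathcal C$.

Let $B=\bigoplus_gB_g$ be a $G$-graded dg ring or ring spectrum. We call this grading the *weight*. The perfect graded right $B$-modules form a $G$-category $\operatorname{Perf}^G(B)$, on which $G$ acts by translating weights. We write $K_B$ and $O(B)$ for its invariants. Explicitly,
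$$K_B(X)=K(B\#X),$$
where the category $B\#X$ has object set $X$ and morphisms $\bigoplus_{gx=y}B_g$ from $x$ to $y$.

By graded Morita theory, a $G$-category generated by the translates of one object $S$ is $\operatorname{Perf}^G(B)$ for $B=\bigoplus_g\operatorname{map}(gS,S)$. For example, if $G$ acts on a ring $R$, then $\operatorname{Perf}R\simeq\operatorname{Perf}^G(R\rtimes G)$.

**Lemma 2.1.** *If $C$ is concentrated in trivial weight and $V$ is a graded $C$-bimodule, then the tensor algebra $T=T_CV$ satisfies $O(T)=0$.*

*Proof.* Let $\Gamma$ be the free group on the set $G$, with its canonical map $\varphi:\Gamma\to G$. Giving $V_g$ the weight of the generator $[g]$ makes $T$ a $\Gamma$-graded ring, and $T\#X=T\#\varphi^*X$. The assembly map for $T$ is therefore the assembly map for $\Gamma$, relative to the family of subgroups with virtually cyclic image in $G$. This family contains all virtually cyclic subgroups of $\Gamma$.

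Bunke, Kasprowski and Winges [BKW] prove, in particular, that for a free group $\Gamma$ the obstruction vanishes for every $\Gamma$-category. Subgroups of free groups are free, so the transitivity principle [Lü] gives the claim. ∎

**Lemma 2.2.** *If $D$ is a connective graded ring spectrum and $\pi_0D$ is concentrated in trivial weight, then $O(D)=0$.*

*Proof.* Let $C$ be the part of $D$ of trivial weight. Consider connective graded ring spectra under $C$ with the same $\pi_0$ as $C$. The functor $\tau_{\ge1}$ from these to $1$-connective graded $C$-bimodules is conservative, preserves geometric realisations, and has left adjoint $T_C$. The bar resolution of this adjunction gives $D\simeq|T_\bullet|$, where each $T_n$ is a tensor algebra over $C$ and $\pi_0T_\bullet$ is constant.

K-theory preserves realisations of connective ring spectra with constant $\pi_0$. Indeed, the nonpositive K-groups depend only on $\pi_0$, and $BGL(-)^+$ preserves such realisations. Apply this to the finite full subcategories of $T_\bullet\#X$ and pass to the colimit. We obtain $K_D\simeq|K_{T_\bullet}|$, and Lemma 2.1 applies. ∎

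## 3. Attaching cells

Rings and bimodules are now $G$-graded, with $G$ possibly trivial. Complexes are cohomological, and $sW=W[1]$.

Let $C$ be an ordinary ring. Call a complex $N$ of left $C$-modules *flat* if $-\otimes_CN$ preserves acyclic complexes. Flat complexes are closed under shifts, degreewise split extensions, filtered colimits, and tensor products of bimodule complexes. A quasi-isomorphism between flat complexes remains one after tensoring on the left with any complex.

For flat $N$, write $N\ge r$ if
$$H^i(Y\otimes_CN)=0\qquad\text{for all right $C$-modules $Y$ and all }i<r.$$
If $Y$ is a complex with cohomology in degrees $\ge a$, then $Y\otimes_CN$ has cohomology in degrees $\ge a+r$. This follows by writing $Y$ as the colimit of its truncations. Hence these bounds add under tensor products.

An *algebra over $C$* is an augmented dg ring $B=C\oplus J$ whose augmentation ideal $J$ is flat. It is an *$r$-algebra* if $J\ge r$. Put $\widetilde K_B=\operatorname{cofib}(K_C\to K_B)$ and $\widetilde O(B)=O(\widetilde K_B)$.

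Now let $C\to B$ be any map to a dg ring. Let $W$ be a dg $C$–$B$-bimodule that is flat over $C$, and let $\mu:W\to B$ be a bimodule map. Its cone is
$$Q=B\oplus sW,\qquad d(sw)=\mu(w)-s(dw).$$
Define
$$B\langle W\rangle=T_B(B\otimes_CsW)=\bigoplus_{i\ge0}B\otimes_C(sW)^{\otimes_C i},$$
with the derivation that extends the differential of $Q$. Let $F_i$ be the subcomplex of terms with at most $i$ factors $sW$. A dg ring map $B\langle W\rangle\to B'$ is the same as a dg ring map $B\to B'$ together with an extension to a map of dg bimodules $Q\to B'$.

We also define an algebra over $C$ by
$$W^+=C\oplus W,\qquad w\cdot w'=w\mu(w').$$

**Lemma 3.1.** *There is an equivalence, natural in $(B,W,\mu)$,*
$$\operatorname{cofib}(K_B\to K_{B\langle W\rangle})\simeq\Sigma\widetilde K_{W^+}.$$

*Proof.* Modules in this proof are graded, and generation includes translation of weights.

Let $\Lambda$ be the dg category with two objects $p,p'$ and
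$$\operatorname{End}(p)=B,\quad \operatorname{End}(p')=C,\quad \operatorname{Hom}(p,p')=Q,\quad \operatorname{Hom}(p',p)=0.$$
A right $\Lambda$-module is a pair $(Y,Z)$ of a $C$-module and a $B$-module, with a map $Y\otimes_CQ\to Z$. The representable modules are $h=(0,B)$ and $h'=(C,Q)$. The element $1\in Q$ gives an injection $h\to h'$ with cokernel $S=(C,sW)$.

*The quotient by $S$.* The inclusion $Q\subset B\langle W\rangle$ defines a dg functor $\Lambda\to B\langle W\rangle$, and extension of scalars along it kills $S$. The restriction of the free module is $N=(B\langle W\rangle,B\langle W\rangle)$, which is right orthogonal to $S$.

Filter $N$ by the submodules $(F_{i-1},F_i)$ for $i\geq0$, where $F_{-1}=0$. The first is $h$. The subsequent quotients are $Y_i\otimes_CS$, where $Y_i=B\otimes_C(sW)^{\otimes(i-1)}$. Since $W$ is flat, these tensor products are derived, so they lie in the localising subcategory generated by $S$.

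Thus $N$ is the localisation of $h$. The quotient category is generated by $h$, whose graded endomorphism ring there is $N(p)=B\langle W\rangle$.

*The endomorphisms of $S$.* Write $Q[-1]=W\oplus\theta B$, where $\theta$ has degree one and $w$ has differential $dw-\theta\mu(w)$. The endomorphism ring of the fibre of $h\to h'$ is $B\oplus C\oplus Q[-1]$, with
$$(b,c,q)(b',c',q')=(bb',cc',qb'+cq'),\qquad d(b,c,q)=(db,0,dq+\theta(b-c)).$$
The map $c+w\mapsto(c+\mu(w),c,w)$ embeds $W^+$ as a dg subring. Its cokernel $B\oplus\theta B$ is contractible.

By the Thomason–Neeman theorem [Ne], we obtain a natural exact sequence
$$\operatorname{Perf}^G(W^+)\to\operatorname{Perf}^G(\Lambda)\to\operatorname{Perf}^G(B\langle W\rangle).$$
Killing $h$ instead gives a cofibre sequence $K_B\to K_\Lambda\to K_C$. The cofibre in the statement is therefore the cofibre of the composite $K_{W^+}\to K_\Lambda\to K_C$. Up to sign, this composite is the augmentation. ∎

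**Proposition 3.2.** *Let $B=C\oplus J\to B'=C\oplus J'$ be a map of algebras over $C$. Then $\operatorname{cofib}(K_B\to K_{B'})$ has an exhaustive increasing filtration with quotients $\Sigma\widetilde K_{W_k^+}$ for $k\ge0$, where:*

- *$W_0$ is the mapping fibre of $J\to J'$;*
- *up to quasi-isomorphism, $W_{k+1}$ has an exhaustive increasing filtration with quotients $J'\otimes_C(sW_k)^{\otimes i}$ for $i\ge1$.*

*All of this is natural in the map $B\to B'$.*

*Proof.* Put $W=W_0$, and let $\mu$ be the projection to $J\subset B$. The canonical quasi-isomorphism $Q\to B'$ gives a map of algebras $B_1=B\langle W\rangle\to B'$. Repeat the construction with this map to obtain $W_1,B_2,W_2,\dots$.

Each map $B_k\to B_{k+1}$ factors over $B'$ through a complex $Q_k$ that maps quasi-isomorphically to $B'$. So $\operatorname{colim}B_k\to B'$ is a quasi-isomorphism, and Lemma 3.1 gives the filtration of the cofibre.

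It remains to describe $W_1$, since the later steps are identical. As $Q\to B'$ is a quasi-isomorphism, so is $W_1\to B_1/Q$. Filter $B_1$ by the subcomplexes
$$\Phi_i=F_i\oplus\big(C\otimes_C(sW)^{\otimes(i+1)}\big).$$
Then $\Phi_0=Q$, and for $i\geq 1$ we have
$$\Phi_i/\Phi_{i-1}=(Q/C)\otimes_C(sW)^{\otimes i}\simeq J'\otimes_C(sW)^{\otimes i}.\qquad∎$$

**Corollary 3.3.** *If $B$ is an $r$-algebra with $r\ge1$, then $\widetilde K_B$ has an exhaustive increasing filtration with quotients $\Sigma\widetilde K_{E_k}$, where each $E_k$ is an $(r+1)$-algebra.*

*Proof.* Apply Proposition 3.2 to $C\to B$. We have $W_0=J[-1]\ge r+1$. If $W_k\ge r+1$, then $W_{k+1}\ge2r\ge r+1$. ∎

## 4. A vanishing range

In this section $G$ is trivial.

**Theorem 4.1.** *Let $C$ have weak global dimension at most $d$, where $d\ge2$. If $B=C\oplus J$ is an $r$-algebra with $r\ge1$, then $\widetilde K_j(B)=0$ for all integers $j\ge d-r$.*

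For a $B$-module $L$, write $\bar L=L\otimes_B^{\mathbf L}C$.

**Lemma 4.2.** *Let $B$ be an $r$-algebra with $r\geq1$, and let $L$ be a perfect $B$-module.*

1. *If $\bar L=0$, then $L=0$.*
2. *Suppose that $\bar L$ has cohomology in degrees $\le b$, that $Y\in D(C)$ has cohomology in degrees $\ge a$, and that $a+r\ge b+2$. Then every map $\bar L\to Y$ is the reduction of a map $L\to Y\otimes_CB$.*

*Proof.* Let $M$ be a $B$-module with cohomology in degrees $\ge m$. Put $M_0=M$ and $M_{k+1}=M_k\otimes_B^{\mathbf L}J$. There are triangles
$$M_{k+1}\to M_k\to\bar M_k.$$
For $N=J$ or $N=C$, the bar construction filters $M_k\otimes_B^{\mathbf L}N$ with quotients $M_k\otimes_C(sJ)^{\otimes i}\otimes_CN$. By induction, $M_k$ and $\bar M_k$ have cohomology in degrees $\ge m+kr$. In particular, $\operatorname{holim}M_k=0$.

Hence $\operatorname{RHom}_B(L,M)$ is a homotopy limit of finite extensions of the complexes
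$$\operatorname{RHom}_B(L,\bar M_k)=\operatorname{RHom}_C(\bar L,\bar M_k).$$

For (1), take $M=B$. We get $\operatorname{RHom}_B(L,B)=0$, so $L=0$ because $L$ is perfect.

For (2), take $M=Y\otimes_CJ$. Then $\operatorname{RHom}_B(L,M)$ has cohomology in degrees $\ge a+r-b\ge2$. The obstruction to lifting along $Y\otimes_CB\to Y$ lies in its first cohomology group, so it vanishes. ∎

**Lemma 4.3.** *If $Z\in D(C)$ has Tor-amplitude in $[a,c]$, then every map from a perfect complex to $Z$ factors through a perfect complex with Tor-amplitude in $[a,c]$.*

*Proof.* Represent $Z$ by a complex $Z^a\to\dots\to Z^c$ with $Z^a$ flat and the other terms free. Represent the given map by a chain map from a bounded complex $P$ of finitely generated projectives.

By Lazard's theorem, $\operatorname{coker}(P^{a-1}\to P^a)\to Z^a$ factors through a finitely generated free module $Z_1^a$. For $a<i\le c$, successively choose a finitely generated free summand $Z_1^i\subset Z^i$ containing the images of $Z_1^{i-1}$ and $P^i$. The map factors through the complex $Z_1$. ∎

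*Proof of Theorem 4.1.* **The case $j=0$.** Here $r\ge d$. Let $L$ be perfect, and let $\bar L$ have Tor-amplitude in $[a,b]$. We show by induction on $b-a$ that $[L]$ comes from $K_0(C)$.

If $b-a\le r-2$, Lemma 4.2(2) lifts the identity of $\bar L$ to a map $L\to\bar L\otimes_CB$. This map is an equivalence by Lemma 4.2(1).

Otherwise $b-a\ge d-1$. Put
$$Y=H^b(\bar L)[-b],\qquad Z=\operatorname{fib}(\bar L\to Y).$$
Since $Y$ has Tor-amplitude in $[b-d,b]$ and $H^b(Z)=0$, the complex $Z$ has Tor-amplitude in $[a,b-1]$.

As $r\ge2$, the map $\bar L\to Y$ lifts to $L\to Y\otimes_CB$. Write $Y$ as a filtered colimit of perfect complexes. By compactness, the lift factors through $P\otimes_CB$ for some perfect complex $P$ over $Y$.

The induced map $\operatorname{fib}(\bar L\to P)\to Z$ factors through a perfect complex $Z_1$ with Tor-amplitude in $[a,b-1]$, by Lemma 4.3. Put $P_1=\operatorname{cofib}(Z_1\to\bar L)$. Then $\bar L\to P_1$ factors through $P$, so it lifts to $L\to P_1\otimes_CB$.

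The fibre $L'$ of this lift has reduction $Z_1$. We have $[L]=[L']+[P_1\otimes_CB]$, and the induction hypothesis applies to $L'$.

**The case $j=-n<0$.** By the fundamental theorem, $\widetilde K_{-n}(B)$ is a retract of $\widetilde K_0(B[\mathbb Z^n])$. The dg ring $B[\mathbb Z^n]$ is an $r$-algebra over $C[\mathbb Z^n]$, which has weak dimension at most $d+n\le r$. The first case applies.

**The case $j>0$.** Use induction on $j$, for all $r$ at once. In Corollary 3.3 we have $\widetilde K_{j-1}(E_k)=0$, since $j-1\ge d-(r+1)$. Hence $\widetilde K_j(B)=0$. ∎

## 5. Resolving by tensor algebras

Let $G$ be arbitrary again. Call a graded ring $C$ **good** if $\widetilde O(B)=0$ for every $1$-algebra $B$ over $C$. By Corollary 3.3 and descending induction, it suffices to check this for all $r$-algebras, for any one $r\geq1$.

**Proposition 5.1.** *A ring $C$ of finite weak global dimension, concentrated in trivial weight, is good.*

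Fix a bound $d\ge2$ for the dimension of $C$. Let $B$ be an $r$-algebra over $C$, with $r\geq1$. A full subcategory of $B\#X$ on $n$ objects, viewed as a ring, is an $r$-algebra over the product ring $C^n$. Theorem 4.1 and passage to the colimit give
$$\pi_j\widetilde K_B(X)=0\qquad\text{for all $G$-sets $X$ and all }j\ge d-r.\tag{5.1}$$

We need a version of this bound for cubes. Define the *type* of a cube of flat bimodule complexes inductively:

- A $0$-cube $M$ has type $\ge a$ if $M\ge a$.
- An $n$-cube, viewed as a map $M^1\to M^0$ of $(n-1)$-cubes, has type $\ge a$ if $M^0$ has type $\ge a$ and the fibre $\partial M$ has type $\ge a+2$.

Cubes of type $\ge a$ are closed under quasi-isomorphisms, extensions and filtered colimits. In particular, $M^1$ above has type $\ge a$. The shift $s$ lowers the bound by one.

Bounds on types add under objectwise tensor products. This follows by induction on $n$, because $\partial(M\otimes N)$ is an extension of $M^0\otimes\partial N$ by $\partial M\otimes N^1$.

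**Lemma 5.2.** *Let $\mathcal B$ be an $n$-cube of algebras over $C$ whose cube of augmentation ideals has type $\ge a$, where $a\geq1$. For every $X$, the total cofibre of $\widetilde K_{\mathcal B}(X)$ has $\pi_j=0$ for $j\ge d-a-n$.*

*Proof.* For $n=0$ this is (5.1). For $n>0$, apply Proposition 3.2 objectwise to $\mathcal B^1\to\mathcal B^0$.

The $(n-1)$-cube $W_0$ has type $\ge a+2$. If $W_k$ has type $\ge a+2$, then the filtration quotients of $W_{k+1}$ have type $\ge a+i(a+1)\ge a+2$. So every $W_k$ has type $\ge a+2$.

The total cofibre in question is filtered by the suspensions of the total cofibres of $\widetilde K_{W_k^+}(X)$. By induction, these suspensions have $\pi_j=0$ when
$$j-1\ge d-(a+2)-(n-1).$$
This is the stated range. ∎

*Proof of Proposition 5.1.* Let $B$ be a $2$-algebra. Define $n$-cubes $\mathcal B_n$, with augmentation ideals $\mathcal J_n$, by
$$\mathcal B_0=B,\qquad \mathcal B_{n+1}=\big(T_C\mathcal J_n\to\mathcal B_n\big),$$
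where the map is multiplication. On augmentation ideals, this map is split by the inclusion of $\mathcal J_n$. Its fibre is therefore quasi-isomorphic to $\bigoplus_{i\ge2}\mathcal J_n^{\otimes i}$. If $\mathcal J_n$ has type $\ge2$, this fibre has type $\ge4$. Thus every $\mathcal J_n$ has type $\ge2$.

Let $\Theta_n$ be the total cofibre of $\widetilde K_{\mathcal B_n}$. We obtain a sequence of functors on the orbit category
$$\widetilde K_B=\Theta_0\to\Theta_1\to\Theta_2\to\cdots,$$
whose colimit is zero by Lemma 5.2.

The fibre of $\Theta_n\to\Theta_{n+1}$ is the total cofibre of $\widetilde K_{T_C\mathcal J_n}$. By Lemma 2.1, $O$ vanishes at every vertex of this cube. So $O$ sends each map in the sequence to an equivalence. Since $O$ preserves colimits, $\widetilde O(B)=0$. ∎

## 6. Descent

**Proposition 6.1.** *Let $A$ be a graded ring. Let $\mathcal I$ be the smallest class of graded bimodules that is closed under finite direct sums and filtered colimits, and that contains $A\otimes_CA$ for every good graded subring $C$ over which $A$ is left flat. If there is an exact sequence of graded bimodules*
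$$0\to P_c\to\dots\to P_0\to A\to0$$
*with all $P_i\in\mathcal I$, then $A$ is good.*

Note that $\mathcal I$ is also closed under arbitrary direct sums and under direct summands, and that its members are left flat.

*Proof.* Cells are attached over $A$ unless we say otherwise.

First, cells can be attached in stages. Let $0\to W'\to W\to W''\to0$ be a sequence of flat dg $A$–$B$-bimodules that splits after forgetting differentials. Put $B_1=B\langle W'\rangle$. Then
$$B\langle W\rangle=B_1\langle W''\otimes_BB_1\rangle.\tag{6.1}$$
Indeed, the underlying rings agree, and the subcomplex $B_1\oplus(sW''\otimes_BB_1)$ is the cone of the required attaching map.

Moreover, if $W'\ge1$ and $V\ge1$ is a flat $A$–$B$-bimodule, then
$$V\otimes_BB_1\ \text{ is flat and }\ge1,\tag{6.2}$$
because it is filtered with quotients $V\otimes_A(sW')^{\otimes i}$.

*Claim.* Let $P\in\mathcal I$, let $B$ be a dg ring under $A$, and let $W\ge1$ be a flat $A$–$B$-bimodule. For any attaching map, $O(B)\to O(B\langle P\otimes_AW\rangle)$ is an equivalence.

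Suppose first that $P=A\otimes_CA$. Then $B\otimes_A(P\otimes_AW)=B\otimes_CW$, so the target ring is obtained by attaching $W$ **over $C$**. Since $A$ is left flat over $C$, the complex $W$ is flat and $\ge1$ over $C$. By Lemma 3.1, the cofibre is the suspension of $\widetilde O$ of a $1$-algebra over $C$. It vanishes because $C$ is good.

The claim passes to finite direct sums by (6.1) and (6.2). It passes to filtered colimits because both the construction and $O$ preserve them. This proves the claim.

Now let $B=A\oplus J$ be a $(c+1)$-algebra, and attach $J$ along its inclusion in $B$. The map $P_\bullet\otimes_AJ\to J$ is a quasi-isomorphism of flat complexes. The filtration $F_i$ shows that
$$B\langle P_\bullet\otimes_AJ\rangle\to B\langle J\rangle$$
is a quasi-isomorphism.

The complex $P_\bullet\otimes_AJ$ has a finite filtration, split after forgetting differentials, with quotients $P_i\otimes_As^iJ$. Here $s^iJ\ge1$ for $0\le i\le c$. By (6.1), (6.2) and the claim, $O(B)\to O(B\langle J\rangle)$ is an equivalence.

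Since $J^+=B$, Lemma 3.1 identifies the cofibre of this map with $\Sigma\widetilde O(B)$. So $\widetilde O$ vanishes on all $(c+1)$-algebras, and $A$ is good. ∎

**Corollary 6.2.** *Let $G$ act on a ring $R$ of finite weak global dimension. If $H_1,\dots,H_n$ are subgroups of $G$ that lie in $\mathcal X$, then the graded ring $\prod_iR\rtimes H_i$ is good.*

*Proof.* The ring $R^n$ is good by Proposition 5.1. We change one factor at a time. So assume that $A'\times R$ is good, and put $A_H=A'\times(R\rtimes H)$. We prove that $A_H$ is good by induction over the definition of $\mathcal X$. For $L\le H$, the ring $A_H$ is left projective over $A_L$.

Suppose $H$ is a directed union of subgroups $L$ with $A_L$ good. Then $A_H=\operatorname{colim}_LA_H\otimes_{A_L}A_H$, and Proposition 6.1 applies.

Suppose instead that there is a finite-dimensional contractible $H$-CW complex such that $A_L$ is good for every stabiliser $L$. Tensor its cellular chain complex over $\mathbb Z$ with $R\rtimes H$, and let $H$ act diagonally on the left. This gives a finite resolution of the bimodule $R\rtimes H$ by direct sums of the graded bimodules
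$$\mathbb Z[H/L]\otimes(R\rtimes H)\cong(R\rtimes H)\otimes_{R\rtimes L}(R\rtimes H).$$
Each of these is a summand of $A_H\otimes_{A_L}A_H$, and so is $A'$. Add $A'$ in degree zero and apply Proposition 6.1. ∎

## 7. Reduction to weak dimension two

**Proposition 7.1.** *Let $\mathcal A$ be a small $\mathbb Z$-linear category with $G$-action. There are a ring $R$ with $G$-action, of weak global dimension at most $2$, and an equivariant augmentation $R\to\mathbb Z$, with compatible cofibre sequences*
$$O(\operatorname{Perf}(\mathcal A\otimes k))\to O(\operatorname{Perf}(R\otimes k))\to O(\operatorname{Perf}k)$$
*for $k=\mathbb Z$ and $k=\mathbb Z[t]$.*

*Proof.* A *triple* is a sequence
$$P_3\xrightarrow{c}P_2\xrightarrow{b}P_1\xrightarrow{a}P_0,\qquad ab=0,\quad bc=0,$$
of maps between finite direct sums of objects. Call it *solved* if there is a factorisation $b=b'b''$ with $ab'=0$ and $b''c=0$.

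**Step 1: solving one triple.** Define a contravariant and a covariant module over $\mathcal A$ by
$$U(x)=\mathcal A(x,P_2)/c\,\mathcal A(x,P_3),\qquad V(y)=\mathcal A(P_1,y)/\mathcal A(P_0,y)\,a.$$
The pairing $V(y)\otimes U(x)\to\mathcal A(x,y)$ given by $\langle v,u\rangle=vbu$ is well defined. For $g\in G$, define $U_g$, $V_g$ and their pairing in the same way from the translated triple.

Form $\mathcal A_1$ by adjoining objects $q_g$ for $g\in G$, with
$$\mathcal A_1(x,q_g)=U_g(x),\qquad \mathcal A_1(q_g,y)=V_g(y),$$
$$\mathcal A_1(q_g,q_h)=\delta_{gh}\mathbb Z\oplus(U_h\otimes_{\mathcal A}V_g).$$
The summands $\mathbb Z$ supply the identities. Composition is given by the module structures and by the rules $u\circ v=u\otimes v$ and $v\circ u=\langle v,u\rangle$. For instance,
$$(u\otimes v)\circ(u'\otimes v')=u\langle v,u'\rangle\otimes v'.$$
It is associative because the pairings are maps of $\mathcal A$-bimodules.

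The group acts by $gq_h=q_{gh}$, and $\mathcal A$ is a full invariant subcategory. The triple is solved by
$$b''=[\mathrm{id}]\in U(P_2),\qquad b'=[\mathrm{id}]\in V(P_1).$$

**Step 2: the obstruction is unchanged.** The quotient $\operatorname{Perf}(\mathcal A_1\otimes k)/\operatorname{Perf}(\mathcal A\otimes k)$ is generated by the objects $q_g$. Its mapping spectra are
$$\operatorname{cofib}\big(U_h\otimes^{\mathbf L}_{\mathcal A}V_g\to\mathcal A_1(q_g,q_h)\big)\otimes k.$$
These are connective, with $\pi_0=\delta_{gh}k$. The quotient is thus $\operatorname{Perf}^G(D)$ for a ring spectrum $D$ as in Lemma 2.2, and its obstruction vanishes.

**Step 3: iteration.** Solve all triples of $\mathcal A$ by transfinite iteration. Then solve all triples of the resulting category, and repeat countably many times. In the union $\mathcal A'$, every triple is solved. Since $O$ preserves filtered colimits, $\mathcal A\otimes k\to\mathcal A'\otimes k$ induces an equivalence of obstructions.

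Let $Z$ be the kernel of a map $\mathcal A'(-,P_1)\to\mathcal A'(-,P_0)$. The fact that all triples are solved says that every map from a finitely presented module to $Z$ factors through a finite sum of representables. So $Z$ is flat. Hence finitely presented $\mathcal A'$-modules have flat dimension at most $2$. By passage to filtered colimits, so do all modules.

**Step 4: passing to a ring.** Put $I=\bigoplus_{x,y}\mathcal A'(x,y)$ and $R=\mathbb Z\oplus I$. The ideal $I$ has local units, so $\mathbb Z=R/I$ is flat over $R$.

For a right $R$-module $M$, the submodule $MI$ is an $\mathcal A'$-module and $M/MI$ is an abelian group. Their flat dimensions over $R$ are at most $2$ and $1$. So $R$ has weak dimension at most $2$.

Finally, the modules $\mathrm{id}_xR$ span a copy of $\mathcal A'$, their direct sum is $I$, and $\mathbb Z$ is right orthogonal to them. This gives an exact sequence
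$$\operatorname{Perf}(\mathcal A'\otimes k)\to\operatorname{Perf}(R\otimes k)\to\operatorname{Perf}k,$$
and the proposition follows. ∎

## 8. Proofs of the main results

### Proof of Theorem A

The group $G$ is the directed union of the fundamental groups of the finite connected subgraphs of its quotient graph of groups. We may therefore assume that the action is cocompact. By Proposition 7.1, it suffices to prove $O(\operatorname{Perf}R)=0$ for all rings $R$ with $G$-action and finite weak dimension.

Let $P$ be the poset of vertices and edges of the tree, with $e<v$ if $v$ is an endpoint of $e$. Let $R[P]$ be its linearisation over $R$, with the diagonal action of $G$. Its derived category is the category of $P^{\mathrm{op}}$-diagrams in $D(R)$.

For a flag $f=(e<v)$, let $S_f$ be the cone of the map of representables $e\to v$. A diagram is right orthogonal to all $S_f$ exactly when it inverts all arrows. Since the nerve of $P$ is contractible, the constant diagram functor identifies $D(R)$ with this subcategory. We get an exact sequence of $G$-categories
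$$\mathcal N\to\operatorname{Perf}R[P]\to\operatorname{Perf}R,$$
where $\mathcal N$ is generated by the objects $S_f$.

The middle term has an invariant semiorthogonal decomposition into $\operatorname{Perf}R\otimes\{\text{vertices}\}$ and $\operatorname{Perf}R\otimes\{\text{edges}\}$. All stabilisers are FJ groups, so its obstruction vanishes. It remains to prove $O(\mathcal N)=0$.

For flags $f=(e<v)$ and $f'=(e'<v')$, the complex of maps $S_f\to S_{f'}$ is
$$\operatorname{Hom}(e,e')\oplus\operatorname{Hom}(v,v')\to\operatorname{Hom}(e,v'),$$
in degrees $0$ and $1$. There are three cases:

- If $f=f'$, it is quasi-isomorphic to its subcomplex $R\cdot\mathrm{id}$.
- If the flags share exactly one entry, it is acyclic.
- If they share no entry, it is $R[-1]$ when $e<v'$, and zero otherwise.

Keep $R\cdot\mathrm{id}$ in the first case, zero in the second, and the whole complex in the third. This defines a $G$-invariant, quasi-equivalent dg subcategory.

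Choose representatives $f_1,\dots,f_n$ for the orbits of flags. Their stabilisers $H_i$ are edge stabilisers. The graded endomorphism ring of $\bigoplus_iS_{f_i}$ in this subcategory is
$$B=A\oplus M[-1],\qquad A=\prod_iR\rtimes H_i.$$
Here $M=\bigoplus_{i,j}\bigoplus_{g\in Y_{ij}}Rg$, where $Y_{ij}$ is the set of $g$ for which the pair $(gf_j,f_i)$ contributes $R[-1]$. Each $Y_{ij}$ is a union of cosets $H_ig$, so $M$ is a projective left $A$-module.

Thus $B$ is a $1$-algebra over $A$, and $A$ is good by Corollary 6.2. Therefore
$$O(\mathcal N)=O(B)\simeq O(A)=\bigoplus_iO(\operatorname{Perf}R\otimes G/H_i)=0.\qquad∎$$

### Proof of Corollary B

(1) Use induction on the length of the cyclically reduced relator. If the relator involves at most one generator, the group is a free product of cyclic groups, and Theorem A applies.

Otherwise, by the Magnus–Moldavanskii method [LS, IV.5], the group embeds in an HNN extension of a one-relator group with a shorter relator. The associated subgroups are free, so they lie in $\mathcal X$. Apply Theorem A and pass to the subgroup.

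(2) A virtually cyclic subgroup of $Q$ is trivial or infinite cyclic. Its preimage is $N$ or $N\rtimes\mathbb Z$. The latter acts on a line with all stabilisers equal to $N$, so it is an FJ group by Theorem A. The inheritance property for extensions recalled in Section 1 now applies.

(3) Finite cohomological dimension implies torsion-freeness, passes to subgroups, and is preserved by the three operations. Apply (2) and Theorem A. ∎

### Proof of Theorem C

The first assertion says that $O(\operatorname{Perf}\mathcal A)\to O(\operatorname{Perf}\mathcal A[t])$ is an equivalence. By Proposition 7.1, we may replace $\mathcal A$ by a ring $R$ of finite weak dimension.

The ring $A=R\rtimes G$ is good by Corollary 6.2. We have $A[t]=A\langle A[-1]\rangle$, with zero attaching map. By Lemma 3.1, the cofibre of $O(A)\to O(A[t])$ is
$$\Sigma\widetilde O(A\oplus A[-1])=0.$$

Applying this result repeatedly shows that the simplicial spectrum $O(\operatorname{Perf}\mathcal A[\Delta^\bullet])$ is constant. Its realisation is the cofibre of the assembly map for $KH$. ∎

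### Proof of Theorem D

We have $T_AM=A\langle M[-1]\rangle$, with zero attaching map. Lemma 3.1 gives
$$K_n(T_AM)\cong K_n(A)\oplus\widetilde K_{n-1}(A\oplus M[-1]).$$
By Theorem 4.1 with $r=1$, the last group vanishes for $n\ge d$.

For sharpness, run the construction of Section 7 with $G$ trivial and $\mathcal A=\mathbb Z[x]/(x^2)$. Start with the trace $\tau(m+nx)=n$. At each step, extend it to the endomorphisms of the new object by
$$\tau(\mathrm{id})=0,\qquad \tau(u\otimes v)=\tau(\langle v,u\rangle).$$
The identity $\tau(fg)=\tau(gf)$ for the old category shows that this extension is well defined and satisfies the same identity.

We obtain a ring $R$ of weak dimension at most $2$, an additive trace $\tau:R\to\mathbb Z$, and an element $x$ with $x^2=0$ and $\tau(x)=1$. The formula
$$\gamma(t)\longmapsto\tau\operatorname{tr}\big(\gamma(0)^{-1}\gamma'(0)\big)$$
defines a homomorphism $GL(R[t])\to\mathbb Z$. It vanishes on $GL(R)$ and sends $1+tx$ to $1$. Hence $NK_1(R)\ne0$.

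The ring $R[\mathbb Z^{d-2}]$ has weak dimension at most $d$. By the fundamental theorem, its $NK_{d-1}$ contains $NK_1(R)$ as a summand. ∎

**Remark.** The ring $R$ disproves the conjecture of Vogel as recorded in [Bi], which predicts vanishing Nil groups for a class of rings containing all rings of finite weak dimension. I have not compared the notion of regularity in [Bi] with the one in [V2]. No result of either paper is used here.
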